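\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\SG}{{\mathfrak{S}}}
\newcommand{\ft}{{\mathfrak{t}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\cH}{{\mathbf{H}}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cB}{{\mathcal{B}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\hG}{{\hat{G}}}
\newcommand{\hT}{{\hat{T}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Lift}{\operatorname{Lift}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\EP}{\operatorname{EP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fr}{{\mathrm{Fr}}}
\renewcommand{\leq}{\leqslant}
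\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{abschnitt}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Prasad's conjecture for Iwahori-spherical discrete series]{On Prasad's
conjecture for Iwahori-spherical discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. Prasad's conjecture
expresses the number of $\bG(F)$-invariant linear forms on a representation
of $\bG(E)$ in terms of its Langlands parameter. We prove it for all
square-integrable representations with an Iwahori-fixed vector, when $E/F$
is unramified and $\bG$ is a semisimple group which splits over $E$. The
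proof is uniform in the type of $\bG$. It treats all the relevant $F$-forms
together, by means of one module based on the twisted involutions in the
extended affine Weyl group.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $E/F$ be a quadratic extension of $p$-adic fields and $\bG$ be a
quasi-split connected semisimple group over $F$. Let $\pi$ be an irreducible
square-integrable representation of $\bG(E)$, with Langlands parameter
$(\phi,\rho)$; here, $\rho$ is an irreducible representation of the finite
centraliser $A$ of $\phi$. Prasad \cite[Conj.~2]{Pr} has predicted how the
invariant linear forms on $\pi$ can be read off from $(\phi,\rho)$.
\begin{itemize}
\item[(1)] There is a certain quadratic character $\omega$. One adds up the
numbers $\dim\Hom_{\bG'(F)}(\pi,\omega)$ over the pure inner forms $\bG'$
of $\bG$ which become trivial over $E$.
\item[(2)] There is a certain quasi-split $F$-form $\bG^{\mathrm{op}}$ of
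$\bG$. The group $A$ acts on the finite set of extensions of $\phi$ to a
parameter for $\bG^{\mathrm{op}}(F)$.
\item[(3)] The sum in (1) should be the multiplicity of $\rho$ in the
permutation representation given by (2).
\end{itemize}
Much is known in type $A$; see, for example, \cite{AP}, \cite{BP2},
\cite{FLO}. For groups of arbitrary type, the results closest to ours are the
following.
\begin{itemize}
\item The Steinberg representation of a split group was treated by Broussous
and Court\`es \cite{BC}, for $E/F$ unramified.
\item Beuzart-Plessis \cite{BP1} expressed the multiplicity of any
square-integrable representation as an integral of its character, and settled
the Steinberg case in general.
\item For $E/F$ unramified and $\bG$ split and simply connected, Broussous
\cite{Br} gave a numerical criterion for an Iwahori-spherical $\pi$ to have
an invariant form. He worked it out when the space of Iwahori-fixed vectors
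has dimension~$1$.
\end{itemize}
We shall prove that (3) holds whenever $E/F$ is unramified, $\bG$ splits
over $E$ and $\pi$ has a non-zero Iwahori-fixed vector. There is no
restriction on $p$, on the root system or on the isogeny type, and we also
determine each term of the sum in (1). As far as we know, this case was open
even for split groups. We do not treat ramified extensions, nor the members
of an $L$-packet which have no Iwahori-fixed vector.

Our starting point is Geck's proof \cite{Ge} of Kottwitz' conjecture in type
$D_n$. He views twisted involutions as ordinary involutions in an extended
group, and handles the split and the quasi-split case with a single signed
permutation module for that group. We do the same for an extended affine Weyl
group, where the twistings correspond to the forms $\bG'$. It is the combined
module which has a simple description in terms of the dual group.

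In Section~\ref{sec:forms}, we fix the notation and state the conjecture. In
Section~\ref{sec:module}, we study the affine version $\Upsilon$ of the
involution module of Kottwitz \cite{Ko} and Lusztig--Vogan \cite{LV}. The
main result there is Proposition~\ref{dual}, which realises $\Upsilon$ by
functions on a variety of square roots in an extension of the dual group.

In Section~\ref{sec:building}, we show that the sum in (1) is an
Euler--Poincar\'e pairing with $\Upsilon$; see Corollary~\ref{mEP}. This is
where square-integrability is used.

In Section~\ref{sec:roots}, we evaluate this pairing. We count square roots
in the dual group over a field with $r$ elements, using a formula of Lusztig
\cite{LuS}, and put $r=1$ in the resulting polynomial identity. This yields
Theorem~\ref{main} and Corollary~\ref{mainc}. They are $p$-adic counterparts
of the formulae of Kottwitz \cite{Ko} and Lusztig \cite{LuI} for finite
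groups, in which square roots also appear.

\section{Twisted involutions and Galois forms} \label{sec:forms}

From now on, $F$ is a finite extension of $\mathbb{Q}_p$ with residue field
$\F_q$, and $E$ is its unramified quadratic extension. The group $\bG$ is
connected, semisimple, quasi-split over $F$ and split over $E$. We set
$G=\bG(E)$.

\begin{abschnitt} \label{setup}
Fix an $F$-pinning of $\bG$, with maximal torus $T$, cocharacter lattice $X$,
roots $\Phi\supseteq\Phi^+$ and Weyl group $W_0$. It determines an apartment
$\cA$ in the building $\cB$ of $G$, an origin in $\cA$, a fundamental alcove
and an Iwahori subgroup $I$. Let
\[ W=X\rtimes W_0=W_{\mathrm{aff}}\rtimes\Omega,\]
where $\Omega$ is the stabiliser of the fundamental alcove. We write $s_i$
for the simple reflections of $W_{\mathrm{aff}}$, $\alpha_i$ for the simple
affine roots and $\ell$ for the length.

The generator $\gamma$ of $\mathrm{Gal}(E/F)$ induces an automorphism
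$w\mapsto w^\diamond$ of $W$. We form the semidirect products of $G$, $W$ and
$W_0$ with $\langle\gamma\rangle$, where $\gamma$ has order $2$ even if
$\diamond=1$. Let
\[ \cX\subseteq G\gamma,\qquad \cI\subseteq W\gamma,\qquad
\cI_0\subseteq W_0\gamma\]
be the sets of involutions in these cosets. Every $\theta\in\cX$ defines an
$F$-form of $\bG$, whose group of $F$-points is the centraliser $G^\theta$.
The set $\cX/G$ of $G$-conjugacy classes is $H^1(\mathrm{Gal}(E/F),G)$, so it
indexes the pure inner forms in the introduction.
\end{abschnitt}

\begin{abschnitt} \label{dualgroup}
Let $\hG$ be the complex dual group, with centre $Z$, maximal torus
$\hT=\Hom(X,\C^\times)$ and Chevalley generators $e_i,f_i$. The elements of
$\Phi$ are cocharacters of $\hT$. Each $\zeta\in Z$ defines an unramified
character $\chi_\zeta$ of $G$, with value $\lambda(\zeta)$ on $I\lambda wI$
for $\lambda\in X$, $w\in W_0$. Let $Z^\diamond$ be the group of
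$\diamond$-fixed elements in $Z$, and set
\[ \langle\theta,\zeta\rangle:=\chi_\zeta(g)\in\{\pm1\}\qquad
\mbox{for $\theta=g\gamma\in\cX$ and $\zeta\in Z^\diamond$}.\]
By Kottwitz \cite[\S1]{Ko2}, this embeds $\cX/G$ into the character group of
$Z^\diamond$. Prasad's character $\omega$ is the restriction to $G^\theta$ of
$\chi_z$, where $z:=\prod_{\alpha\in\Phi^+}\alpha(-1)\in Z$.

Let $w_0\in W_0$ be the longest element and $\sigma$ be the pinned
automorphism of $\hG$ which acts on $X$ as $-w_0\gamma$. The $L$-group of
$\bG^{\mathrm{op}}$ is $\hG\rtimes\langle\sigma\rangle$, again with $\sigma$
of order~$2$.
\end{abschnitt}

\begin{abschnitt} \label{KL}
Consider pairs $(s,\varphi)$, where $\varphi\colon\mathrm{SL}_2(\C)\to\hG$ is
an algebraic homomorphism, $s\in\hG$ commutes with its image, and
$A:=C_\hG(s,\varphi)$ is finite. These are the discrete unramified parameters
for $G$, with $s$ the image of the Frobenius element of $E$. Put
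$u=\varphi\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$ and
$y=su$. Then $A$ is the component group of $C_\hG(y)$.

Let $\cS$ be the variety of Borel subgroups of $\hG$ containing $y$. It is
the disjoint union of the subvarieties $\cS_t$ on which the image of $y$ in
the abstract torus $\hT$ is $t$. Here, $t$ runs over the $W_0$-orbit $O$ of
elements of $\hT$ conjugate to $s$. The group $A\times W$ acts on
$H^*(\cS,\C)$: the action of $W_0$ is Springer's, normalised to be trivial
when $y$ is regular unipotent, and $\lambda\in X$ acts on $H^*(\cS_t)$ by
$\lambda(t)$. We write $H^*(\cS)_\rho=\Hom_A(\rho,H^*(\cS))$.

For a real number $v\geq1$, let $\cH_v$ be the Iwahori--Hecke algebra of $W$
with $(T_{s_i}+1)(T_{s_i}-v^2)=0$. Thus, $\cH_q$ is the Hecke algebra of
$(G,I)$ and $\cH_1=\C[W]$. We need the following results of Kazhdan--Lusztig
\cite{KL}, extended to all isogeny types by Reeder \cite{Re2}; for (b), see
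also \cite[\S5]{Re1} and \cite{ABPS}.
\begin{itemize}
\item[(a)] The irreducible square-integrable representations $\pi$ of $G$
with $\pi^I\neq0$ are the $\pi(s,\varphi,\rho)$, indexed by conjugacy classes
of triples where $\rho$ is an irreducible representation of $A$ with
$H^*(\cS)_\rho\neq0$. The Steinberg representation has $s=1$, and
$\pi(s,\varphi,\rho)\otimes\chi_z=\pi(zs,\varphi,\rho)$.
\item[(b)] There is a continuous family of $\cH_v$-modules $N_v$ $(v\geq1)$
such that $N_q=\pi(s,\varphi,\rho)^I$ and $N_1$ has the same composition
factors as $H^*(\cS)_\rho\otimes\det$. Here, $\det$ is the sign character of
$W_0$, extended trivially to $X$.
\end{itemize}
\end{abschnitt}

An extension of $(s,\varphi)$ to a parameter for $\bG^{\mathrm{op}}(F)$ is
determined by the image of the Frobenius element of $F$. So these extensions
form the finite set
\[ \Lift(s,\varphi):=\{g\in\hG\sigma\mid g^2=s\mbox{ and $g$ commutes with
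the image of $\varphi$}\}.\]
On this set, $A$ acts by conjugation and $Z^\diamond$ acts by left
multiplication. In our setting, the conjecture reads as follows.

\begin{conj}[Prasad \protect{\cite{Pr}}] \label{prasad}
For $\pi=\pi(s,\varphi,\rho)$, we have
\begin{center}
\fbox{$\displaystyle\sum_{\theta\in\cX/G}\dim\Hom_{G^\theta}(\pi,\omega)=
\dim\Hom_A\bigl(\rho,\C[\Lift(s,\varphi)]\bigr)$.}
\end{center}
\end{conj}

\begin{rem} \label{conv}
Some authors replace $s$ by $s^{-1}$, or $\rho$ by its dual, in (\ref{KL}).
This does not affect the right hand side: inversion is an equivariant
bijection $\Lift(s,\varphi)\to\Lift(s^{-1},\varphi)$, and permutation
representations are self-dual.
\end{rem}

\section{The affine involution module} \label{sec:module}

For a point or facet $x$ of $\cB$, let $U_x$ be the pro-unipotent radical of
the corresponding parahoric subgroup.

\begin{abschnitt} \label{h90}
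Let $\theta\in\cX$ and $x\in\cB$. Let $D$ be either $U_x\cap U_{\theta x}$
or, if $x$ lies in an alcove, the intersection of the Iwahori subgroups of
$x$ and $\theta x$. Then
\[ H^1(\langle\theta\rangle,D)=1.\]
Indeed, intersect $D$ with the Moy--Prasad filtration at the midpoint of $x$
and $\theta x$. Each successive quotient is the group of $\F_{q^2}$-points of
a connected group over $\F_q$, with $\theta$ as Frobenius map. It remains to
use Lang's theorem and successive approximation.
\end{abschnitt}

The next result is the affine form of a computation in \cite{LV}; compare
also \cite{BC}.

\begin{lem} \label{orbits}
The $I$-conjugacy classes in $\cX$ are the sets $\cX\cap IwI$, $w\in\cI$. Let
$a_w$ be their characteristic functions. Then $T_oa_w=a_{owo^{-1}}$ for
$o\in\Omega$ and, with $v=q$,
\[ T_{s_i}a_w=\left\{\begin{array}{ll}
va_w+(v+1)a_{s_iw}&\mbox{if $s_iw=ws_i>w$},\\
(v^2-v-1)a_w+(v^2-v)a_{s_iw}&\mbox{if $s_iw=ws_i<w$},\\
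a_{s_iws_i}&\mbox{if $s_iw\neq ws_i>w$},\\
(v^2-1)a_w+v^2a_{s_iws_i}&\mbox{if $s_iw\neq ws_i<w$}.
\end{array}\right.\]
\end{lem}

\begin{proof}
If $IwI$ meets $\cX$, then $w\in\cI$. Conversely, let $w\in\cI$ and let $n$
be a representative normalising $T$. Then $n^2$ lies in the maximal compact
subgroup $T_0$ of $T(E)$. Conjugation by $n$ is the Galois action of an
unramified form of $T$, so $T_0$ has trivial Tate cohomology and $nT_0$
contains an involution $\theta$. Any involution in $IwI$ is $I$-conjugate to
one in $\theta I$, which then lies in
$\theta I\cap I\theta=\theta(I\cap\theta I\theta)$. By (\ref{h90}), it is
$I$-conjugate to $\theta$.

By the quadratic relation, it suffices to prove the formulae when $s_iw>w$.
Let $P=I\cup Is_iI$. We have to find the double coset of $g^{-1}\theta g$ for
each of the $q^2+1$ cosets $gI\subseteq P$. If $s_iw\neq ws_i$, then
$\ell(s_iws_i)=\ell(w)+2$. So we get $w$ once and $s_iws_i$ in all other
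cases. If $s_iw=ws_i$, then $w$ fixes $\alpha_i$. Hence $\theta$ normalises
the group generated by $T_0$ and the affine root groups for $\pm\alpha_i$.
Choosing $g$ in this group, we obtain a semilinear involution of
$P/I=\mathbb{P}^1(\F_{q^2})$. Its $q+1$ fixed points give $w$, and the other
points give $s_iw$.
\end{proof}

\begin{abschnitt} \label{ups}
By Lusztig \cite{LuB}, applied to $W_{\mathrm{aff}}$ and to each involution
in $\Omega\gamma$, the above formulae define an $\cH_v$-module $M_v$ for
every $v$. For each $k$, the $a_w$ with $\dim\cA^w\leq k$ span a submodule of
$M_1$. Let $\Upsilon$ be the associated graded $W$-module. It has a basis
$\{a_w\mid w\in\cI\}$ which is permuted by $\Omega$, and
\[ s_i.a_w=\left\{\begin{array}{cl}-a_w&\mbox{if $w(\alpha_i)=-\alpha_i$},\\
a_{s_iws_i}&\mbox{otherwise}.\end{array}\right.\]
These are the formulae used in \cite[\S2, \S5]{Ge}. As in that paper, they
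can be restated in terms of roots. Let $\Phi_w$ be the finite set of affine
roots $\beta$ with $w(\beta)=-\beta$. Then $a_w$ transforms like the product
of the positive elements of $\Phi_w$, since $\alpha_i$ is the only positive
affine root which $s_i$ makes negative.

Write $w=\lambda x$, where $x\in\cI_0$, $\lambda\in X$ and
$x(\lambda)=-\lambda$. Put $\Phi_x=\{\alpha\in\Phi\mid x(\alpha)=-\alpha\}$.
Then $\Phi_w$ consists of the $\alpha-\frac12\langle\alpha,\lambda\rangle$
with $\alpha\in\Phi_x$ and $\langle\alpha,\lambda\rangle$ even. Let
$b_{\lambda,x}=\pm a_w$ correspond to the product of those elements of
$\Phi_w$ for which $\alpha\in\Phi^+$. For $\mu\in X$ and $s_i\in W_0$, we
obtain
\begin{equation*}
\mu.b_{\lambda,x}=b_{\lambda+\mu-x(\mu),x}\qquad\mbox{and}\qquad
s_i.b_{\lambda,x}=\pm b_{s_i(\lambda),s_ixs_i},\tag{a}
\end{equation*}
with a minus sign precisely when $\alpha_i\in\Phi_x$ and
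$\langle\alpha_i,\lambda\rangle$ is even. We let $\zeta\in Z^\diamond$ act on
$a_w$ by the scalar $\lambda(\zeta)=\pm1$. This is the value of
$\langle\theta,\zeta\rangle$ on $\cX\cap IwI$. The action commutes with that
of $\cH_v$ on $M_v$ and of $W$ on $\Upsilon$.

In the same way, $W_0$ acts on a space with basis $\{c_x\mid x\in\cI_0\}$,
where $c_x$ transforms like the product of the positive roots in $\Phi_x$.
The centraliser of $x$ acts on $c_x$ by Kottwitz' character $\varepsilon_x$.
\end{abschnitt}

\begin{abschnitt} \label{tori}
Let $\delta$ be the involutive automorphism of $\hG$ such that
$\delta(t)=(t^\diamond)^{-1}$ for $t\in\hT$, $\delta(e_i)=f_{i^\diamond}$ and
$\delta(f_i)=e_{i^\diamond}$. We work in $\hG\rtimes\langle\delta\rangle$.
Let $n_w\in N_\hG(\hT)$ $(w\in W_0)$ be the Tits representatives. We have
$n_{s_i}^2=\alpha_i(-1)$ and $\delta(n_{s_i})=n_{s_i^\diamond}^{-1}$. For
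$x=w\gamma\in\cI_0$, put $g_x=n_w\delta$. Since $w^\diamond=w^{-1}$, we have
$\delta(n_w)=n_w^{-1}$. Hence
\[ g_x^2=1\qquad\mbox{and}\qquad g_xtg_x^{-1}=x(t)^{-1}\quad(t\in\hT).\]
Let $\cT_x$ be the set of $\hT$-conjugacy classes in $\hT g_x$, and
$\cT=\coprod_{x\in\cI_0}\cT_x$. (Such sets are familiar from the theory of
real groups; see \cite{AC}.) Each class is a coset of the torus
$(\hT^x)^\circ$, whose Lie algebra we denote by $\ft^x$. So the ring
$\C[\cT_x]$ of regular functions has the basis
\[ f_{\lambda,x}\colon tg_x\mapsto\lambda(t)\qquad
(\lambda\in X,\ x(\lambda)=-\lambda).\]
The group $W_0$ acts on $\cT$ by conjugation, and $Z^\diamond$ acts by left
multiplication. The squaring map $\cT\to\hT$, $tg_x\mapsto t\,x(t)^{-1}$, is
finite and $W_0$-equivariant. On $\cT_x$, its differential is injective with
cokernel $\ft^x$. We make $\C[\cT]$ into a $W$-module by letting $\mu\in X$
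act as multiplication by $g\mapsto\mu(g^2)$.
\end{abschnitt}

\begin{prop} \label{dual}
The map $b_{\lambda,x}\mapsto f_{\lambda,x}\otimes c_x$ is an isomorphism of
$W\times Z^\diamond$-modules
\begin{center}
\fbox{$\displaystyle\Upsilon\cong\bigoplus_{x\in\cI_0}\C[\cT_x]\otimes c_x$.}
\end{center}
\end{prop}

\begin{proof}
It is clear that the map commutes with $X$ and $Z^\diamond$. Let $s_i\in W_0$
and $x=w\gamma$. We have
\[ n_{s_i}g_xn_{s_i}^{-1}=n_{s_i}n_wn_{s_i^\diamond}\delta.\]
Assume first that $s_ix\neq xs_i$. If $\ell(s_ixs_i)=\ell(x)+2$, then the
right hand side is $g_{s_ixs_i}$. Since $s_i$ acts on $\cT$ as an involution,
it sends the class of $g_x$ to that of $g_{s_ixs_i}$ also when the length
drops. Hence $s_i.f_{\lambda,x}=f_{s_i(\lambda),s_ixs_i}$. We also have
$s_i.c_x=c_{s_ixs_i}$.

Now assume that $s_ix=xs_i$. Then $n_wn_{s_i^\diamond}=n_{s_i}n_w$, so the
right hand side is $\alpha_i(-1)g_x$. Hence
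$s_i.f_{\lambda,x}=(-1)^{\langle\alpha_i,\lambda\rangle}f_{s_i(\lambda),x}$.
If $x(\alpha_i)=\alpha_i$, then $\langle\alpha_i,\lambda\rangle=0$ and
$s_i.c_x=c_x$. If $x(\alpha_i)=-\alpha_i$, then $s_i.c_x=-c_x$. In all cases,
the sign agrees with (\ref{ups})(a).
\end{proof}

For a finite-dimensional $W$-module $N$ and $\zeta\in Z^\diamond$, we set
\[ \EP_\zeta(N):=\sum_{j\geq0}(-1)^j\tr\bigl(\zeta,\Ext_W^j(\Upsilon,N)\bigr).\]
For $t\in\hT$, let $N[t]$ be the corresponding generalised eigenspace of $X$
in $N$.

\begin{cor} \label{EP}
We have
\[ \EP_\zeta(N)=\frac{1}{|W_0|}\sum_{w\in W_0}\;\sum_{x\in\cI_0}\;
\sum_{\substack{g\in\cT_x\\ \zeta w(g)=g}}
\varepsilon_x(w)\det(1-w,\ft^x)\,\tr\bigl(w,N[g^2]\bigr).\]
\end{cor}

\begin{proof}
Both sides are additive in $N$, so we may assume that $X$ acts semisimply.
The space $\Ext_W^j(\Upsilon,N)$ consists of the $W_0$-invariants in
$\Ext^j_{\C[\hT]}(\Upsilon,N)$. By Proposition~\ref{dual} and the Koszul
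resolution for the immersions $\cT_x\to\hT$, the latter space is canonically
\[ \bigoplus_{x\in\cI_0}\;\bigoplus_{g\in\cT_x}
\Lambda^j(\ft^x)\otimes c_x^*\otimes N[g^2].\]
Only finitely many terms are non-zero. Now take the trace of $\zeta w$ and
average over $w$. (Note that $\zeta^2$ acts trivially on $\cT$.)
\end{proof}

\section{Invariant forms and the building} \label{sec:building}

In this section, $V$ is an irreducible square-integrable representation of
$G$ with $V^I\neq0$, equipped with an invariant inner product. We fix
$\theta\in\cX$ and put $H=G^\theta$. Our aim is to find the dimension of the
space $V_H$ of coinvariants, which is dual to $\Hom_H(V,1)$. For a compact
subgroup $U$, let $e_U$ be the operator of averaging over $U$; we write $e_x$
for $e_{U_x}$. For $x\in\cB$, let $\pr(x)\in\cB^\theta$ be the midpoint of
$x$ and $\theta x$. The method of moving towards $\cB^\theta$ goes back to
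\cite{BC}.

\begin{lem} \label{factor}
Let $x\in\cB$ and $m=\pr(x)$. Then $U_m=(U_m\cap H)(U_m\cap U_x)$. In
particular, $e_m\xi=e_{U_m\cap H}\,\xi$ for all $\xi\in V^{U_x}$.
\end{lem}

\begin{proof}
Put $P=U_m\cap U_x$. Choose an apartment containing $x,\theta x$, and a
positive system whose roots satisfy $\alpha(x)\geq\alpha(\theta x)$. In the
Iwahori factorisation of $U_m$, the positive and the toral part lie in $U_x$,
and the negative part lies in $U_{\theta x}$. Hence $U_m=\theta(P)P$;
furthermore, $P\cap\theta(P)=U_x\cap U_{\theta x}$.

Let $g\in U_m$ and write $\theta(g)^{-1}g=b'b$ with $b'\in\theta(P)$,
$b\in P$. Put $g_1=gb^{-1}$. Then $c:=\theta(g_1)^{-1}g_1=\theta(b)b'$ lies
in $\theta(P)$. Since $\theta(c)=c^{-1}$, it also lies in $P$. By
(\ref{h90}), we have $c=\theta(d)^{-1}d$ for some $d\in P\cap\theta(P)$. Then
$g_1d^{-1}\in H$ and $g=(g_1d^{-1})(db)$, as required.
\end{proof}

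\begin{abschnitt} \label{complex}
A ``simplex'' will mean an open simplex $\tau$ of the barycentric subdivision
of $\cB$, that is, a flag of facets $f_0<\dots<f_j$. We put $U_\tau=U_{f_j}$
and $e_\tau=e_{f_j}$, and write $G_\tau,H_\tau$ for the stabilisers. If
$\tau'$ is a face of $\tau$, then $V^{U_\tau}\subseteq V^{U_{\tau'}}$. By
Schneider--Stuhler \cite[II.3.1]{SS} and subdivision, the complex
\[ C_j=\bigoplus_{\dim\tau=j}\tau\otimes V^{U_\tau}\]
is a resolution of $V$ by finitely generated projective smooth $G$-modules.
Hence the complex $D_j:=(C_j)_H$ has $H_0(D)=V_H$.

The set $\cB^\theta$ is a subcomplex of the subdivision. It is the building
of $H$, so $H$ acts cocompactly on it. The simplices in $\cB^\theta$
therefore define a finite-dimensional subcomplex $K\subseteq D$.

We identify $D_j$ with $\bigoplus_\tau(V^{U_\tau})^{H_\tau}$, where $\tau$
runs over the $j$-simplices modulo $H$. Let $\bar D_j$ be the completion for
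the norm given by $\sum_\tau\vol(H_\tau)\|\xi_\tau\|^2$, where $\vol$ is a
Haar measure on $H$.
\end{abschnitt}

\begin{lem} \label{retract}
There is a chain map $R\colon D\to K$ which is the identity on $K$ and is
bounded for the above norm.
\end{lem}

\begin{proof}
For any simplex $\tau$, some apartment contains both $\tau$ and $\theta\tau$,
and $\pr$ is an affine map from $\bar\tau$ to this apartment. So the
non-empty sets $c=\tau\cap\pr^{-1}(f)$, where $f$ is a facet, are the cells
of an $H$-invariant polyhedral subdivision of $\cB$. The number of cells in
$\bar\tau$ is bounded independently of $\tau$, because $\pr(\tau)$ has
bounded diameter. The facet $f=f(c)$ is $\theta$-stable, and $c\mapsto f(c)$
preserves the closure order. For $\dim\tau=j$, define
\[ R(\tau\otimes\xi)=\sum\pm\bigl(f(c_0),\dots,f(c_j)\bigr)\otimes
e_{f(c_j)}\xi\;\in K_j.\]
Here, $\sum\pm(c_0<\dots<c_j)$ is the chain obtained from $\tau$ by first
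subdividing into cells and then barycentrically. Terms with a repeated facet
are omitted.

Subdivision is a chain map, and so is the map induced by an order-preserving
map of posets. Hence we only have to check the coefficient when the last
vertex is removed. Put $f=f(c_j)$ and $f'=f(c_{j-1})$, so that
$U_{f'}\subseteq U_f$. By Lemma~\ref{factor},
\[ e_f\xi=e_{U_f\cap H}\,\xi=e_{U_f\cap H}\,e_{U_{f'}\cap H}\,\xi=
e_{U_f\cap H}\,e_{f'}\xi.\]
Since $U_f\cap H$ fixes the remaining vertices, $e_f\xi$ and $e_{f'}\xi$ give
the same element of $K_{j-1}$. Thus, $R$ is a chain map. If
$\tau=(f_0<\dots<f_j)$ lies in $\cB^\theta$, then the cells in $\bar\tau$ are
its faces. The only term which survives has $c_k=(f_0<\dots<f_k)$ for all
$k$. So $R$ is the identity on $K$.

Choose a compact set $\Sigma\subseteq\cB^\theta$ with $H\Sigma=\cB^\theta$,
and a compact open subgroup $H'\subseteq H$ fixing $\Sigma$ pointwise. Let
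$R_\tau$ be the restriction of $R$ to $\tau\otimes V^{U_\tau}$. If
$\pr(\tau)$ meets $\Sigma$, then
$\|R_\tau\|^2\leq C\sum_f\|e_fe_\tau\|^2$, where $C$ is a constant and $f$
runs over a fixed finite set of facets. The same holds for all
$H'$-translates of $\tau$, and there are at least $\vol(H')/\vol(H_\tau)$ of
them. Hence
\[ \sum_{\tau\bmod H}\vol(H_\tau)^{-1}\|R_\tau\|^2\leq
C\vol(H')^{-1}\sum_f\sum_{\text{all }\tau}\|e_fe_\tau\|^2.\]
The right hand side is finite, since $G$ has finitely many orbits on
simplices and the matrix coefficients of $V$ are square-integrable. So $R$ is
bounded, by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem} \label{exact}
The differentials of $D$ are bounded, and $\bar D$ is exact in positive
degrees.
\end{lem}

\begin{proof}
We first recall why $L^2(G/H)$ is tempered; see also \cite{BP1}. By Lang's
theorem, there is a $\theta$-stable Iwahori subgroup $I'$. The characteristic
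function of $I'H/H$ is a cyclic vector. Up to a constant, its matrix
coefficient on a double coset of $I'$ of length $l$ is the proportion of the
cosets in it which meet $H$. There are $q^{2l}$ cosets, and at most $q^l$ of
them are $\theta$-stable. So the coefficient is $O(q^{-l})$ and lies in
$L^{2+\epsilon}(G)$ for all $\epsilon>0$. By \cite[Theorem~1]{CHH}, the
representation $L^2(G/H)$ is weakly contained in the regular one.

For any tempered unitary representation $\Pi$, the complex
$C(\Pi):=(\Pi^\infty\otimes C)_G$ consists of the Hilbert spaces
$\bigoplus_{\tau\bmod G}(\Pi\otimes V^{U_\tau})^{G_\tau}$. Let $U$ be a small
compact open subgroup. The terms of $C(\Pi)$ are cut out by projections in a
matrix algebra over the unital $C^*$-algebra $e_UC_r^*(G)e_U$, and the
differentials $\partial$ are given by elements of that matrix algebra. None
of these elements depends on $\Pi$. Let
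$\Delta_j=\partial\partial^*+\partial^*\partial$, an element of the corner
algebra for degree $j$.

If $\Pi$ is irreducible, then the kernel of $\Delta_j$ on $C_j(\Pi)$ is dual
to $\Ext_G^j(V,(\Pi^\infty)^\vee)$. By a theorem of Meyer \cite{Me}, the
higher $\Ext$ groups from a square-integrable to an irreducible tempered
representation of a semisimple group vanish. So, for $j>0$, the positive
element $\Delta_j$ has no null vector in any irreducible representation of
the corner algebra. It is therefore invertible, and $C(\Pi)$ is exact in
positive degrees for every tempered $\Pi$.

Finally, $C(L^2(G/H))=\bar D$. Indeed, $\xi\in(V^{U_\tau})^{H_\tau}$
corresponds to the $G_\tau$-equivariant function supported on $G_\tau H/H$
whose value at the base point is $\xi$ divided by the volume of this set. Its
squared norm is $\vol(H_\tau)\|\xi\|^2$, up to a factor which only depends on
the $G$-orbit of $\tau$.
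\end{proof}

\begin{prop} \label{euler}
We have
\[ \dim\Hom_H(V,1)=\sum_\tau(-1)^{\dim\tau}\dim(V^{U_\tau})^{H_\tau},\]
where $\tau$ runs over the simplices in $\cB^\theta$ modulo $H$.
\end{prop}

\begin{proof}
Let $k\in K_j$ be a cycle, where $j>0$. By Lemma~\ref{exact}, we have
$k=\partial b$ for some $b\in\bar D_{j+1}$. By Lemma~\ref{retract}, $R$
extends to a chain map $\bar D\to K$, and so $k=Rk=\partial Rb$. Thus, the
Euler characteristic of $K$ is $\dim H_0(K)$. The map $H_0(K)\to H_0(D)=V_H$
is injective because $R$ induces a left inverse. It is surjective by
Lemma~\ref{factor}, since $V$ is spanned by the spaces $V^{U_x}$.
\end{proof}

We now put all the forms together.

\begin{cor} \label{mEP}
Let $V=\pi(s,\varphi,\rho)$ and $\zeta\in Z^\diamond$. Then
\[ \sum_{\theta\in\cX/G}\langle\theta,\zeta\rangle\dim\Hom_{G^\theta}(V,1)=
\EP_\zeta\bigl(H^*(\cS)_\rho\otimes\det\bigr).\]
\end{cor}

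\begin{proof}
By Proposition~\ref{euler}, the left hand side is a sum over the $G$-orbits
of pairs $(\theta,\tau)$ with $\theta\tau=\tau$. We may take $\tau$ in the
closure of the fundamental alcove, running over representatives of the
$W$-orbits of simplices in $\cA$. Fix such a $\tau$. Let $\cX_\tau$,
$\cI_\tau$, $W_\tau$ be the sets of elements of $\cX$, $\cI$, $W$ which fix
it. Let $\cH_{v,\tau}\subseteq\cH_v$ be the subalgebra with basis indexed by
$W_\tau$, and let $M_{v,\tau}\subseteq M_v$, $\Upsilon_\tau\subseteq\Upsilon$
be spanned by the $a_w$ with $w\in\cI_\tau$. By Frobenius reciprocity, the
contribution of $\tau$ is $(-1)^{\dim\tau}$ times the trace of $\zeta$ on
\[ \Hom_{G_\tau}\bigl(V^{U_\tau},C^\infty(\cX_\tau)\bigr)=
\Hom_{\cH_{q,\tau}}(V^I,M_{q,\tau}).\]
Here we use Lemma~\ref{orbits}, and the fact that $V^I$ generates
$V^{U_\tau}$ as a $G_\tau$-module \cite{MP}.

The algebras $\cH_{v,\tau}$ are semisimple for all $v\geq1$, so
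multiplicities are constant in continuous families of modules. Apply this to
$N_v$ from (\ref{KL})(b) and to the two eigenspaces of $\zeta$ in
$M_{v,\tau}$. We see that the above trace equals the trace of $\zeta$ on
$\Hom_{W_\tau}(\Upsilon_\tau,N_1)$.

Now consider the $W$-equivariant complex
$\bigoplus_{\tau\subseteq\cA}\tau\otimes\Upsilon_\tau$. Its terms are sums of
the projective modules $\Ind_{W_\tau}^W(\Upsilon_\tau)$. As a complex of
vector spaces, it is the direct sum over $w\in\cI$ of the chain complexes of
the non-empty affine spaces $\cA^w$. So it is a resolution of $\Upsilon$.
Hence our alternating sum equals $\EP_\zeta(N_1)$, which only depends on the
composition factors of $N_1$.
\end{proof}

\section{Square roots in the dual group} \label{sec:roots}

Let $(s,\varphi,\rho)$ be as in (\ref{KL}). In analogy with
$\Lift(s,\varphi)$, we define the finite $A\times Z^\diamond$-set
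\[ \Sq(s,\varphi):=\{g\in\hG\delta\mid g^2=s\mbox{ and $g$ commutes with the
image of $\varphi$}\}.\]

\begin{thm} \label{main}
For $\pi=\pi(s,\varphi,\rho)$ and $\zeta\in Z^\diamond$, we have
\begin{center}
\fbox{$\displaystyle\sum_{\theta\in\cX/G}\langle\theta,\zeta\rangle
\dim\Hom_{G^\theta}(\pi,1)=
\tr\bigl(\zeta,\Hom_A(\rho,\C[\Sq(s,\varphi)])\bigr)$.}
\end{center}
\end{thm}

We postpone the proof to (\ref{proof}) and first draw the main consequence.

\begin{cor} \label{mainc}
For every $\theta\in\cX$, the dimension of
$\Hom_{G^\theta}(\pi(s,\varphi,\rho),\omega)$ is the multiplicity of
$\rho\boxtimes\langle\theta,\cdot\rangle$ in the representation of
$A\times Z^\diamond$ on $\C[\Lift(s,\varphi)]$. Furthermore,
Conjecture~\ref{prasad} holds.
\end{cor}

\begin{proof}
Let $t_0=\exp\bigl(\frac{\pi\sqrt{-1}}{2}\sum_{\alpha\in\Phi^+}\alpha\bigr)
\in\hT$ and $\sigma'=t_0g_{w_0\gamma}$. Conjugation by $g_{w_0\gamma}$ sends
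$e_i$ to $-\sigma(e_i)$ and fixes $t_0$, while $t_0$ acts by $-1$ on each
$e_i$. So $\sigma'$ acts on $\hG$ as $\sigma$, and $\sigma'^2=t_0^2=z$. Hence
$h\sigma\mapsto h\sigma'$ is an equivariant bijection
$\Lift(s,\varphi)\to\Sq(zs,\varphi)$. Apply Theorem~\ref{main} to
$\pi(s,\varphi,\rho)\otimes\chi_z=\pi(zs,\varphi,\rho)$. The case $\zeta=1$
is Conjecture~\ref{prasad}. The first assertion follows because the
characters $\langle\theta,\cdot\rangle$, $\theta\in\cX/G$, are distinct.
\end{proof}

We shall compare Corollary~\ref{EP} with a count over finite fields. The use
of Green functions at the value $1$ to compute Euler--Poincar\'e pairings is
due to Reeder \cite{Re1}.

\begin{abschnitt} \label{finite}
The group $\hG\rtimes\langle\delta\rangle$, the pair $(s,\varphi)$ and its
finite centraliser are defined over a finitely generated ring. Reduce them to
an algebraic closure of a finite field of large odd characteristic. This
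changes neither the finite equivariant sets $\Sq(s,\varphi)$ and
$\cT_O:=\{g\in\cT\mid g^2\in O\}$, nor the graded $A\times W_0$-module
$H^*(\cS)=\bigoplus_tH^*(\cS_t)$. We keep the same notation.

Choose a split Frobenius map $\Fr_0$ over $\F_r$ which commutes with $\delta$
and $\varphi$, and fixes all elements of $A$, $\Sq(s,\varphi)$, $O$ and
$\cT_O$. By \cite{DLP}, we may also assume that $\cS$ has no odd cohomology
and that $\Fr_0$ acts on $H^{2j}(\cS)$ as $r^j$. These conditions persist
when $r$ is replaced by a power, so they hold for infinitely many $r$. Fix
$\zeta\in Z^\diamond$. Since $\zeta\delta(\zeta)=1$, there is a Frobenius map
$\Fr$ on $\hG\rtimes\langle\delta\rangle$ which agrees with $\Fr_0$ on $\hG$
and sends $\delta$ to $\zeta\delta$. We consider the class function
\[ \Psi(h):=|\{g\in(\hG\delta)^\Fr\mid g^2=h\}|\qquad(h\in\hG^\Fr).\]
\end{abschnitt}

\begin{abschnitt} \label{DL}
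For $w\in W_0$, let $\hT_w$ be an $\Fr$-stable maximal torus of type $w$; we
identify $(\hT_w,\Fr)$ with $(\hT,w\Fr)$. Let $R_w$ and ${}^*R_w$ be
Deligne--Lusztig induction and restriction of class functions. For $a\in A$,
let $y_a\in\hG^\Fr$ be the conjugate of $y$ obtained by twisting with $a$. We
use the following facts; see \cite[Chap.~12]{DM} for (a), (b), and
\cite{LuG} together with the character formula for (c).
\begin{itemize}
\item[(a)] For $t\in\hT_w^\Fr$ and $L=C_\hG(t)^\circ$, we have
\[ ({}^*R_w\psi)(t)=|\hT_w^\Fr|\,|L^\Fr|^{-1}\sum_{u'}Q^L_{\hT_w}(u')\,
\psi(tu'),\]
where $u'$ runs over the unipotent elements of $L^\Fr$ and $Q$ denotes a
Green function.
\item[(b)] The orthogonal projection onto the uniform functions is
$|W_0|^{-1}\sum_wR_w\circ{}^*R_w$.
\item[(c)] For $r$ large, we have
\[ (R_w\psi)(y_a)=\sum_{t\in O,\,w(t)=t}\psi(t)\sum_{j\geq0}
r^j\tr\bigl((a,w),H^{2j}(\cS_t)\bigr).\]
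\item[(d)] The class function $Y_\rho$ which has value $\tr\rho(a)$ at $y_a$
and vanishes on all other classes is uniform.
\end{itemize}
Let us justify (d). By the character formula, it suffices to show that
$u'\mapsto Y_\rho(s'u')$ is a linear combination of Green functions of
$C_\hG(s')^\circ$, for every $\Fr$-fixed conjugate $s'$ of $s$. Now $\cS$ is
a disjoint union of copies of the Springer fibre of $u$ in $C_\hG(s)^\circ$.
So all constituents of the restriction of $\rho$ to the component group of
$u$ in $C_\hG(s)^\circ$ occur in the cohomology of that fibre. By
\cite[\S24]{LuC}, the corresponding local systems belong to the Springer
correspondence, and the characteristic functions of the $\Fr$-stable ones are
linear combinations of Green functions. This proves (d).
\end{abschnitt}

\begin{abschnitt} \label{signs}
Let $w\in W_0$. For a $w$-stable subset $\Sigma=-\Sigma$ of $\Phi$, choose
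representatives $\Sigma^+$ of $\Sigma/\{\pm1\}$ and consider the parity of
$|w(\Sigma^+)\setminus\Sigma^+|$. It does not depend on the choice. Assume
that $w$ commutes with $x\in\cI_0$. The resulting sign is $\det(w)$ for
$\Sigma=\Phi$ and $\varepsilon_x(w)$ for $\Sigma=\Phi_x$. Denote it by
$\varepsilon'_x(w)$ for $\Sigma=\Phi^x:=\{\alpha\mid x(\alpha)=\alpha\}$. On
the remaining roots, $\langle x,-1\rangle$ acts with orbits of size $4$. So
we can choose $x$-stable representatives, and the parity is even. Hence
\[ \varepsilon'_x(w)=\varepsilon_x(w)\det(w).\]
\end{abschnitt}

\begin{lem} \label{restr}
Let $w\in W_0$ and $t\in O$ be such that $w(t)=t$. Then
\[ ({}^*R_w\Psi)(t)=\sum_{x\in\cI_0}\;
\sum_{\substack{g\in\cT_x,\ g^2=t\\ \zeta w(g)=g}}
\varepsilon'_x(w)\det(r-w,\ft^x).\]
\end{lem}

\begin{proof}
We use the following result of Lusztig \cite[Theorem~3.4]{LuS}. Let $L$ be a
connected reductive group over $\F_r$, with $r$ odd. Let $S$ be an
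$\Fr$-stable maximal torus, and $\iota$ be an $\F_r$-automorphism of $L$ with
$\iota^2=1$. Write $e(\cdot)$ for $-1$ raised to the $\F_r$-rank. Then
\[ \sum_{u'}Q_S^L(u')=|S^\Fr|^{-1}\sum_he(S)\,
e\bigl(C_L(((h^{-1}Sh)^\iota)^\circ)\bigr),\]
where $u'$ runs over the $\iota$-fixed unipotent elements of $L^\Fr$, and $h$
over the elements of $L^\Fr$ such that $h^{-1}Sh$ is $\iota$-stable.

Take $S=\hT_w$ and $L=C_\hG(t)^\circ$. Unipotent elements have unique
unipotent square roots. So, by the Jordan decomposition, $\Psi(tu')$ is the
number of $g\in(\hG\delta)^\Fr$ which commute with $u'$ and satisfy $g^2=t$.
Every $g\in(\hG\delta)^\Fr$ with $g^2=t$ induces an automorphism $\iota$ of
$L$ as above. Sum Lusztig's formula over these $g$, and replace $g$ by
$hgh^{-1}$. With (\ref{DL})(a), this gives
\[ ({}^*R_w\Psi)(t)=\sum_ge(S)\,e\bigl(C_L((S^g)^\circ)\bigr),\]
where $g$ runs over the square roots of $t$ in $(\hG\delta)^\Fr$ which
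normalise $S$.

Now pass to $(\hT,w\Fr)$, so that $g\in\hT g_x$ for some $x\in\cI_0$. A root
is trivial on $(\hT^g)^\circ$ if and only if it is fixed by $x$. All such
roots belong to $L$, because $t$ has the form $t'x(t')^{-1}$. So the
centraliser in question has coroots $\Phi^x$, and the sign is
$\varepsilon'_x(w)$. The $\hT$-conjugacy class of $g$ is stable under the
twisted Frobenius map precisely when $\zeta w(g)=g$ in $\cT$. In that case it
is a torsor under $(\hT^x)^\circ$, so it has $\det(r-w,\ft^x)$ rational
points.
\end{proof}

\begin{lem} \label{count}
There are integers $k(g)\geq0$, independent of $r$, such that
\[ \Psi(y_a)=\sum_{\substack{g\in\Sq(s,\varphi)\\ \zeta aga^{-1}=g}}r^{k(g)}
\qquad\mbox{for all $a\in A$}.\]
\end{lem}

\begin{proof}
As above, $\Psi(y_a)$ is the number of fixed points of
$g\mapsto a\Fr(g)a^{-1}$ on the set of all $g\in\hG\delta$ which commute with
$u$ and satisfy $g^2=s$. The centraliser of $(s,u)$ in
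$\hG\rtimes\langle\delta\rangle$ is the semidirect product of the finite
centraliser of $(s,\varphi)$ with a connected unipotent group $U$. A
semisimple element of it is $U$-conjugate to its image in the finite factor,
and has connected centraliser in $U$. So our set is the disjoint union of the
$U$-conjugacy classes of the elements $g\in\Sq(s,\varphi)$. Such a class is
stable if and only if $\zeta aga^{-1}=g$. It then has $r^{k(g)}$ rational
points, where $k(g)$ is its dimension.
\end{proof}

\begin{abschnitt} \label{proof} {\bf Proof of Theorem~\ref{main}.}
The centraliser of $y_a$ in $\hG^\Fr$ has order $|C_A(a)|\,r^{\dim U}$, with
$U$ as in the previous proof. So the scalar product of a class function
$\psi$ with $Y_\rho$ is
\[ r^{-\dim U}|A|^{-1}\sum_{a\in A}\psi(y_a)\,\overline{\tr\rho(a)}.\]
By (\ref{DL})(d), this has the same value for $\Psi$ and for its uniform
projection. We evaluate the first by Lemma~\ref{count}, and the second by
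(\ref{DL})(b), (c) and Lemma~\ref{restr}. This yields
\begin{multline*}
\frac{1}{|A|}\sum_{a\in A}\overline{\tr\rho(a)}
\sum_{\substack{g\in\Sq(s,\varphi)\\ \zeta aga^{-1}=g}}r^{k(g)}\\
=\frac{1}{|W_0|}\sum_{w,x}\;\sum_{\substack{g\in\cT_x\cap\cT_O\\
\zeta w(g)=g}}\varepsilon'_x(w)\det(r-w,\ft^x)\sum_{j\geq0}
r^j\tr\bigl(w,H^{2j}(\cS_{g^2})_\rho\bigr).
\end{multline*}
Both sides are polynomials in $r$ whose coefficients do not depend on $r$,
and they agree for infinitely many values. So they agree at $r=1$. The left
hand side becomes the trace of $\zeta$ on $\Hom_A(\rho,\C[\Sq(s,\varphi)])$.
By (\ref{signs}) and Corollary~\ref{EP}, the right hand side becomes
$\EP_\zeta(H^*(\cS)_\rho\otimes\det)$. The theorem now follows from
Corollary~\ref{mEP}. \qed
\end{abschnitt}

\begin{exmp} \label{exD}
Let $n\geq2$ and let $\bG$ be the split or the unramified quasi-split form of
$\mathrm{SO}_{2n}$. Then $\omega=1$. The two $L$-groups which occur for
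$\bG^{\mathrm{op}}$ are $\mathrm{SO}_{2n}(\C)\times\Z/2\Z$ and
$\mathrm{O}_{2n}(\C)$. If $u$ has $k$ Jordan blocks, then the centraliser of
$(s,\varphi)$ in $\mathrm{O}_{2n}(\C)$ is $(\Z/2\Z)^k$. So, in both cases,
$\Lift(s,\varphi)$ is empty unless $s=1$. If $s=1$, then it has $2^{k-1}$
elements, on which $A$ acts trivially and $Z^\diamond=\{\pm1\}$ acts freely.
Hence $\pi(s,\varphi,\rho)$ has a non-zero $\bG(F)$-invariant form if and
only if $s=1$ and $\rho=1$. The space of such forms then has dimension
$2^{k-2}$. This is parallel to \cite[\S5]{Ge}, where only the
$\diamond$-special characters occur, each with multiplicity a power of~$2$.
\end{exmp}

\begin{exmp} \label{exE}
In types $G_2$ and $E_8$, we have $Z=1$, and $\Lift(s,\varphi)$ is the set of
square roots of $s$ in $C_\hG(\varphi)$.

For $u$ of type $G_2(a_1)$, this group is $\SG_3$. If $s=1$, then
$\Hom_{\bG(F)}(\pi,1)$ has dimension $2$ for $\rho=1$ and dimension $1$ for
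the reflection representation. If $s$ has order $2$ or $3$, then $\rho=1$ and
the dimension is $0$ or $1$, respectively.

For $u$ of type $E_8(a_7)$ and $s=1$, we have $A=\SG_5$, acting on its $26$
elements of order at most $2$. We obtain the following values.
\[ \begin{array}{c|cccccc}
\rho&(5)&(4,1)&(3,2)&(3,1^2)&(2^2,1)&(2,1^3)\\ \hline
\dim\Hom_{\bG(F)}(\pi,1)&3&2&2&0&1&0\end{array}\]
\end{exmp}

\end{document}
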